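\documentclass{amsart}

\usepackage{amssymb}
\usepackage{amsthm}
\usepackage{amsmath}

\newtheorem{theorem}{\bf Theorem}
\newtheorem{lemma}{\bf Lemma}[section]
\newtheorem{proposition}{\bf Proposition}[section]
\numberwithin{equation}{section}

\newcommand{\R}{{\mathbb R}}
\newcommand{\rn}{{\mathbb R}^n}
\newcommand{\B}{{\mathcal B}}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Coercive GJMS operators and constant $Q$-curvature]{Coercive GJMS operators on a compact Riemannian manifold: A priori bounds and conformal classes without constant $Q$-curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A conformal class on a compact manifold contains a metric of constant $Q$-curvature of order $2k$ when the GJMS operator is coercive and has a positive Green's function. We show that coercivity alone is not enough. For every $k\geq 2$ we find open sets of metrics whose GJMS operator is coercive, and whose conformal classes contain metrics of positive $Q$-curvature but none of constant $Q$-curvature. For the Paneitz operator this happens in every dimension $n\geq 12$. For $k\geq 3$ we obtain it in all dimensions $n\geq 2k+8$ outside one residue class modulo $4$, and with positive scalar curvature when $k\geq 5$. The main analytic step is an a priori bound for nonnegative solutions that makes no assumption on the sign of the Green's function.
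\end{abstract}

\section{Introduction}
Let $M$ be a compact connected manifold of dimension $n$ without boundary, and let $k\geq 1$ be an integer with $2k<n$. We set
$$\nu:=\frac{n-2k}{2},\qquad p:=\frac{n+2k}{n-2k},\qquad \Delta_g:=-\hbox{div}_g\nabla .$$
Graham-Jenne-Mason-Sparling \cite{gjms} attached to every metric $g$ a natural differential operator $P_g$ with leading part $\Delta_g^k$. It is self-adjoint (Graham-Zworski \cite{gz}), and
$$P_{\hat g}\varphi=u^{-p}P_g(u\varphi)\qquad\hbox{when }\hat g=u^{2/\nu}g .$$
Branson's $Q$-curvature \cite{branson} is $Q_g:=\nu^{-1}P_g1$. The operator $P_g$ is the conformal Laplacian for $k=1$ and the Paneitz operator for $k=2$. It is \emph{coercive} when its first eigenvalue $\lambda(g)$ is positive. In that case, the conformal class of $g$ contains a metric of constant $Q$-curvature if and only if there is a positive solution to
\begin{equation}\label{eq}
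P_gu=u^p\quad\hbox{in }M .
\end{equation}

\medskip\noindent For $k=1$, coercivity implies the existence of such a solution: this is the positive case of the Yamabe problem, see Lee-Parker \cite{lp}. For $k\geq 2$ a minimizer of the associated functional need not have a sign, and the existence theory has been built on the maximum principle. Mazumdar \cite{maz} proved that a minimizer exists below the Euclidean threshold, and that it has a sign if the Green's function of $P_g$ is positive. For coercive operators with positive Green's function, \eqref{eq} is now completely solved. This is due to Mazumdar-V\'etois \cite{mv} when $n\geq 2k+4$ and $g$ is not locally conformally flat, and to Mazumdar-Ndiaye \cite{mn} in the other cases. For $k=2$, the positivity of the Green's function and the existence of solutions were obtained from curvature conditions by Gursky-Malchiodi \cite{gm} and Hang-Yang \cite{hy}. By Gursky-Hang-Lin \cite{ghl} and M.~Li \cite{li}, these conditions are met as soon as the Paneitz operator is coercive and the Yamabe invariant is positive. For $k=3$, a counterexample to a strong maximum principle was found by Gong-Li-Wei \cite{glw}.

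\medskip\noindent These results leave open whether the positivity of the Green's function is only a convenience of the proofs. In other words, does every conformal class with coercive GJMS operator contain a metric of constant $Q$-curvature? Our main theorem answers this in the negative, for every order $2k\geq 4$. Metrics are smooth and carry the $C^\infty$ topology, and solutions are of class $C^{2k}$.

\begin{theorem}\label{th:main}
Let $k\geq 2$ and $n\geq 2k+8$. If $k\geq 3$, assume also that $n-2k\not\equiv 2\pmod 4$. Then there exist a compact $n$-manifold $M$ and a nonempty open set $\mathcal U$ of metrics on $M$ such that, for all $g\in\mathcal U$:
\begin{itemize}
\item[(i)] $P_g$ is coercive, and $g$ is conformal to a metric of positive $Q$-curvature;
\item[(ii)] the only nonnegative solution to \eqref{eq} is $u\equiv 0$. In particular, no metric conformal to $g$ has constant $Q$-curvature.
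\end{itemize}
For $k=2$, one can take for $M$ the product of a surface of genus two and a torus. For $k\geq 5$, the metrics in $\mathcal U$ can be taken with positive scalar curvature.
\end{theorem}

Thus the hypothesis on the Green's function cannot be removed from \cite{maz} or \cite{mv}, and the theorem of Gursky-Hang-Lin has no general analogue for $k\geq 5$. Theorem \ref{th:main} comes from the following principle: if the maximum principle is lost along a path of coercive metrics, then existence is lost as well.

\begin{theorem}\label{th:path}
Let $k\geq 2$ and $n\geq 2k+8$. Let $(g_s)_{s\in[0,1]}$ be a continuous path of metrics on $M$ such that every $P_{g_s}$ is coercive. Suppose that the first eigenvalue of $P_{g_0}$ is simple with a positive eigenfunction, and that the Green's function of $P_{g_1}$ takes a negative value. Then every $C^{k-1}$-neighbourhood of the path contains a nonempty open set $\mathcal U$ of metrics satisfying {\rm (i)} and {\rm (ii)}.
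\end{theorem}

The hypothesis on $g_0$ holds when its Green's function is positive. In view of (i), testing \eqref{eq} against fixed functions and comparing signs cannot give (ii). We work instead near a metric for which $\lambda=0$ and the first eigenfunction touches zero. There, bounded solutions are close to a multiple of the first eigenfunction, and they change sign when it does so appreciably. The difficulty is that a solution could stay positive by concentrating where the eigenfunction is negative. This is excluded by our third result.

\begin{theorem}\label{th:bound}
Let $k\geq 2$, and let $g_j\to g$ be metrics on $M$ such that the Weyl tensor of $g$ vanishes nowhere. Let $u_j\geq 0$ solve $P_{g_j}u_j=u_j^p$. Suppose that $n\geq 2k+9$, or that $n=2k+8$ and $\|u_j\|_1\to 0$. Then $(u_j)$ is bounded in $L^\infty(M)$.
\end{theorem}

The use of the Weyl tensor in a Pohozaev-type balance is familiar from the Yamabe problem, see Li-Zhang \cite{lz} and Marques \cite{marques}. For the $Q$-curvature it appears in Li-Xiong \cite{lx} and Mazumdar-Premoselli \cite{mp}, where the Green's function is assumed positive. Our proof does not go through isolated simple blow-up points. It looks only at the highest bubble, and uses the convexity of $u\mapsto u^p$ to give a sign to the effect of all the others.

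\medskip\noindent The plan is the following. Theorem \ref{th:bound} is proved in Section \ref{sec:bound}, and applied near a degenerate metric in Section \ref{sec:deg}. In Section \ref{sec:lower} we show that rapid oscillations of the metric subtract a prescribed potential from $P_g$. Section \ref{sec:top} uses this to reach a degenerate metric and to prove Theorem \ref{th:path}. Section \ref{sec:prod} constructs the paths needed for Theorem \ref{th:main}, and Section \ref{sec:rem} discusses what is left open. Two appendices deal with Green's kernels and with the Poincar\'e metric.

\section{A priori bounds}\label{sec:bound}

Integrating \eqref{eq} and using H\"older's inequality, we see that nonnegative solutions satisfy
\begin{equation}\label{L1}
\int_M u^p\,dv_g=\int_M u\,P_g1\,dv_g\leq C\|u\|_1,\qquad\hbox{hence}\qquad \|u\|_p\leq C,
\end{equation}
uniformly for $g$ in a compact set. Since $n=2k+8$ means $\nu=4$, Theorem \ref{th:bound} is a consequence of \eqref{L1} and of the next proposition. We denote the Weyl tensor by $W$.

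\begin{proposition}\label{prop:blow}
Let $n\geq 2k+5$, let $g_j\to g$, and let $u_j\geq 0$ solve $P_{g_j}u_j=u_j^p$. Write $\max u_j=u_j(x_j)=\mu_j^{-\nu}$. Suppose that $\mu_j\to 0$, that $x_j\to x_\infty$ and that $W_g(x_\infty)\neq 0$. Then
$$\liminf_{j\to\infty}\ \mu_j^{\nu-4}\,\|u_j\|_1>0 .$$
\end{proposition}

\noindent{\it Proof of Proposition \ref{prop:blow}:} We are free to pass to subsequences. We often drop the index $j$, and the constants $c,C>0$ do not depend on it.

\medskip\noindent{\bf Step 1: Conformal normal coordinates.} By \cite[Section 5]{lp}, after a conformal change of $g_j$ we have, in normal coordinates at $x_j$,
\begin{equation}\label{cnc}
\begin{gathered}
\det g=1+O(|x|^5),\qquad \Ric(0)=0,\qquad \hbox{Sym}\,\nabla\Ric(0)=0,\\
\nabla R(0)=0,\qquad \Delta_gR(0)=\tfrac16|W(0)|^2,
\end{gathered}
\end{equation}
where $R$ is the scalar curvature. The conformal factor equals $1$ at $x_j$, has zero gradient there, and is built from a finite jet of $g_j$. So it is bounded in $C^\infty$, together with its inverse. We make this change and transform $u_j$ accordingly. The $L^1$ norm is modified by a bounded factor, and now
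$$u(0)=\mu^{-\nu},\qquad \nabla u(0)=0,\qquad 0\leq u\leq C\mu^{-\nu}.$$

\medskip\noindent{\bf Step 2: The error made by a bubble.} Let $U(y)=(1+c_{n,k}|y|^2)^{-\nu}$, where $c_{n,k}>0$ is such that $\Delta^kU=U^p$ in $\rn$. We define
$$U_\mu(x):=\mu^{-\nu}U(x/\mu),\qquad Z_\mu:=\mu\,\partial_\mu U_\mu=\nu\,\frac{c_{n,k}|x|^2-\mu^2}{c_{n,k}|x|^2+\mu^2}\,U_\mu ,$$
so that $\Delta^kZ_\mu=pU_\mu^{p-1}Z_\mu$. On $M$ we use the weights
$$\rho:=\mu+d(x_j,\cdot),\qquad B:=\mu^\nu\rho^{-2\nu}.$$
Expand the coefficients of $P=P_{g_j}$ in Taylor series at $0$. Let $P^{(l)}$ be the sum of the monomials $x^\beta\partial^\alpha$ with $|\beta|-|\alpha|+2k=l$. Then $P^{(0)}=\Delta^k$ and $P^{(1)}=0$. The operators $P^{(2)}$ and $P^{(3)}$ depend linearly and $O(n)$-equivariantly on the curvature tensor at $0$ and on its covariant derivative, respectively. Let $f$ be radial. By invariant theory, $P^{(2)}f$ is a combination with radial coefficients of $R(0)$ and $\Ric(x,x)$, and $P^{(3)}f$ is such a combination of $\nabla_xR$ and $\nabla_x\Ric(x,x)$. All these vanish by \eqref{cnc}. Hence, for $f=U_\mu$ and for $f=Z_\mu$, we have on a ball of fixed radius
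\begin{equation}\label{exp}
Pf=\Delta^kf+P^{(4)}f+O(\mu^\nu\rho^{5-n}),\qquad |P^{(4)}f|\leq C\mu^\nu\rho^{4-n}.
\end{equation}

The integral $\int_{\rn}UP^{(4)}U\,dy$ converges since $2\nu>4$. It is a scalar Riemannian invariant of weight four, so a universal combination of $\Delta_gR$, $R^2$, $|\Ric|^2$ and $|W|^2$ at $0$. By \eqref{cnc}, it equals $-c_0|W(0)|^2$, where $c_0$ depends only on $n$ and $k$. We now use \cite[Proposition 2.1]{mv}: for $n>2k+4$, in conformal normal coordinates, the quotient $\int uPu\,dv_g/\|u\|_{p+1}^2$ of the cut-off bubble equals its Euclidean value minus $C(n,k)(|W(0)|^2+o(1))\mu^4$, with $C(n,k)>0$. By \eqref{exp}, this says that $c_0>0$.

Because $\det g=1+O(|x|^5)$, the operator $P^{(4)}$ is symmetric with respect to $dx$. Differentiating $\int U_\mu P^{(4)}U_\mu\,dx=-c_0|W(0)|^2\mu^4$ in $\mu$, we get
\begin{equation}\label{weyl}
\int_{\rn}Z_\mu P^{(4)}U_\mu\,dx=-2c_0|W(0)|^2\mu^4 .
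\end{equation}
Let $\chi$ be a fixed radial cut-off function, with $0\leq\chi\leq 1$ and $\chi=1$ on $\{|x|\leq r_0\}$. Set $\bar U:=\chi U_\mu$ and $E:=P\bar U-\bar U^p$. By \eqref{exp},
\begin{equation}\label{E}
|E|\leq C\mu^\nu\rho^{4-n}\quad\hbox{in }M,\qquad \int_MB|E|\,dv\leq C\mu^4 .
\end{equation}

\medskip\noindent{\bf Step 3: Convergence.} The functions $v_j(y):=\mu^\nu u(\mu y)$ are bounded. By elliptic estimates, they converge in $C^1_{loc}(\rn)$ to a solution $v\geq 0$ of $\Delta^kv=v^p$ with $v(0)=1$ and $\nabla v(0)=0$. Let $K\geq 0$ and $\mathcal R$ be the kernels of Lemma \ref{lem:param}, and let $\Gamma$ be the fundamental solution of $\Delta^k$. We have $u=K(u^p)+\mathcal Ru$, and $\mathcal Ru$ is bounded by \eqref{L1}. Fatou's lemma gives $v\geq\Gamma*v^p>0$. By Wei-Xu \cite{wx}, the positive solutions of $\Delta^kv=v^p$ in $\rn$ are the translates of the $U_\mu$. Therefore $v=U$.

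\medskip\noindent{\bf Step 4: Weighted estimates.} We define
$$w:=u-\bar U,\qquad N:=u^p-\bar U^p-p\,\bar U^{p-1}w .$$
By convexity, $N\geq 0$ on all of $M$. We have
\begin{equation}\label{w}
Pw=p\,\bar U^{p-1}w+N-E .
\end{equation}
The three quantities to be compared are
$$\sigma:=\int_MB^p|w|\,dv,\qquad \eta:=\int_MBN\,dv,\qquad A:=\|u\|_1+\mu^\nu .$$
Since $N\leq u^p+(p-1)\bar U^p$, it follows from \eqref{L1} that
\begin{equation}\label{A}
\|w\|_1+\|N\|_1\leq CA .
\end{equation}
Lemma \ref{lem:param} gives
\begin{equation}\label{rep}
w=K\big(p\,\bar U^{p-1}w+N-E\big)+O(A).
\end{equation}
Let $\omega\geq 0$ be such that $\int_M\omega(x)d(x,y)^{-2\nu}dv(x)\leq\Lambda B(y)$ for all $y$. Then \eqref{rep} and \eqref{E} yield
$$\int_M\omega|w|\,dv\leq C\Lambda(\sigma+\eta+\mu^4)+CA\|\omega\|_1 .$$
We apply this twice, with $T\geq 1$ and $\delta>\mu$. For $\omega=B^p\,\mathbf 1_{\{\rho>T\mu\}}$ one can take $\Lambda=CT^{-2k}$. For $\omega=\mu^\nu\rho^{4-n}\mathbf 1_{\{\rho<3\delta\}}$ one can take $\Lambda=C\delta^4$, because $2\nu>4$. Both bounds are obtained by splitting the integral into the regions $\rho(x)\leq\rho(y)/2$, $\rho(x)\geq 2\rho(y)$ and the remaining one. In both cases $\|\omega\|_1\leq C\Lambda\mu^\nu$. So, with $C$ independent of $T$ and $\delta$,
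\begin{align}
\int_{\{\rho>T\mu\}}B^p|w|\,dv&\leq CT^{-2k}\,(\sigma+\eta+\mu^4+\mu^\nu A),\label{tail}\\
\int_{\{\rho<3\delta\}}\mu^\nu\rho^{4-n}|w|\,dv&\leq C\delta^4\,(\sigma+\eta+\mu^4+\mu^\nu A).\label{near}
\end{align}

\medskip\noindent{\bf Step 5:} We claim that
\begin{equation}\label{lin}
\sigma\leq C(\eta+\mu^4+\mu^\nu A).
\end{equation}
Otherwise $\eta+\mu^4+\mu^\nu A=o(\sigma)$ along a subsequence. Set $\psi_j(y):=\sigma^{-1}\mu^\nu w(\mu y)$. By the definition of $\sigma$, the sequence $(\psi_j)$ is bounded in $L^1_{loc}(\rn)$. On each fixed ball, $\psi_j$ solves the rescaled form of $Pw=(u^p-\bar U^p)-E$. This is a linear elliptic equation with bounded potential and with right-hand side $O(\mu^4/\sigma)$. Hence $\psi_j\to\psi$ in $C^1_{loc}$ along a subsequence, and $\psi(0)=0$, $\nabla\psi(0)=0$ by Step 1. By \eqref{tail}, no mass is lost at infinity, so that
\begin{equation}\label{mass}
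\int_{\rn}(1+|y|)^{-n-2k}|\psi|\,dy=1 .
\end{equation}
Let $f\in C_c^\infty(\rn)$, and integrate \eqref{rep} against $\omega(x):=\mu^{\nu-n}f(x/\mu)$. The function $K^*\omega$ is bounded by $CB$, and $\mu^\nu(K^*\omega)(\mu\,\cdot)\to\Gamma*f$ locally uniformly. The terms involving $N$, $E$ and $A$ contribute $O(\eta+\mu^4+\mu^\nu A)=o(\sigma)$. Using \eqref{tail} to pass to the limit in the first term, we obtain
$$\psi=\Gamma*(p\,U^{p-1}\psi).$$
The metric $U^{2/\nu}dy^2$ is that of a round sphere $S$, whose GJMS operator satisfies $P_S1=1$. By \eqref{mass}, $\tilde\psi:=\psi/U$ lies in $L^1(S)$, and the last equation reads $\tilde\psi=pP_S^{-1}\tilde\psi$. On spherical harmonics of degree $l$, the operator $P_S$ acts by $\prod_{i=0}^{2k-1}\frac{l+\nu+i}{\nu+i}$, see \cite{branson}. This number increases strictly with $l$ and equals $p$ for $l=1$. So $\tilde\psi$ is a first spherical harmonic. It vanishes at a point together with its gradient, hence $\tilde\psi\equiv 0$. This contradicts \eqref{mass} and proves the claim.

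\medskip\noindent{\bf Step 6: Conclusion.} Fix $0<\delta<r_0/2$. Let $Z:=\chi_\delta Z_\mu$, where $0\leq\chi_\delta\leq 1$ equals $1$ on $\{|x|\leq\delta\}$ and vanishes outside $\{|x|\leq 2\delta\}$. Below, only the constants $C_\delta$ depend on $\delta$. Testing \eqref{w} with $Z$ gives
\begin{equation}\label{poho}
\int_MZN\,dv-\int_MZE\,dv=\int_Mw\,\big(PZ-p\,\bar U^{p-1}Z\big)\,dv .
\end{equation}
By \eqref{exp}, $|PZ-p\,\bar U^{p-1}Z|\leq C\mu^\nu\rho^{4-n}\mathbf 1_{\{\rho<3\delta\}}+C_\delta\mu^\nu$. By \eqref{near}, \eqref{lin} and \eqref{A}, the right-hand side of \eqref{poho} is at most
$$C\delta^4(\eta+\mu^4)+C_\delta\mu^\nu A .$$
By \eqref{exp} and \eqref{weyl},
$$-\int_MZE\,dv=2c_0|W(0)|^2\mu^4+o(\mu^4)\geq c\mu^4 .$$
Finally, let $T_0:=2c_{n,k}^{-1/2}$. We have $|Z|\leq CB$ everywhere, $Z\geq 0$ for $|x|\geq T_0\mu$, and $Z\geq cB$ for $T_0\mu\leq|x|\leq\delta$. On $\{|x|\leq T_0\mu\}$, Step 3 gives $N\leq CB^{p-2}w^2=o(B^{p-1}|w|)$, so the integral of $BN$ over this set is $o(\sigma)$. The integral of $BN$ over $\{d(x_j,\cdot)\geq\delta\}$ is at most $C_\delta\mu^\nu A$, by \eqref{A}. Since $N\geq 0$, it follows that
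$$\int_MZN\,dv\geq c\eta-o(\sigma)-C_\delta\mu^\nu A .$$
Inserting these three bounds into \eqref{poho} and using \eqref{lin}, we find
$$c(\eta+\mu^4)\leq\big(C\delta^4+o(1)\big)(\eta+\mu^4)+C_\delta\mu^\nu A .$$
We fix $\delta$ small. Then $\mu^4\leq C\mu^\nu\|u\|_1+C\mu^{2\nu}$, and $2\nu>4$. Proposition \ref{prop:blow} is proved.\hfill$\Box$

\section{Nonexistence near a degenerate metric}\label{sec:deg}

We call a metric $g_*$ \emph{degenerate} if its Weyl tensor vanishes nowhere, if $\lambda(g_*)=0$ is a simple eigenvalue, and if the corresponding eigenfunction $\phi_*$ is positive almost everywhere. For $g$ near $g_*$, the first eigenvalue is still simple. We let $\phi_g$ be the first eigenfunction with $\|\phi_g\|_2=1$ and $\int\phi_g\,dv_g>0$, and we set $m(g):=\min_M\phi_g$. The maps $g\mapsto\lambda(g)$ and $g\mapsto\phi_g\in C^\infty(M)$ are continuous.

\begin{proposition}\label{prop:deg}
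Let $k\geq 2$, $n\geq 2k+8$, and let $g_*$ be degenerate. There is an open neighbourhood $\mathcal O$ of $g_*$ such that \eqref{eq} has no nonnegative solution $u\not\equiv 0$ when $g$ belongs to the open set
\begin{equation}\label{U}
\mathcal U:=\{g\in\mathcal O:\ m(g)<0\ \hbox{ and }\ 0<\lambda(g)<m(g)^2\}.
\end{equation}
\end{proposition}

\noindent{\it Proof of Proposition \ref{prop:deg}:} If not, there are metrics $g_j\to g_*$ with $m_j<0$ and $0<\lambda_j<m_j^2$, and solutions $u_j\geq 0$, $u_j\not\equiv 0$. We have $m_j\to 0$ because $\phi_*\geq 0$. By \eqref{L1},
$$\int_Mu_j^p\,\phi_*\,dv_{g_j}=\int_Mu_j\,P_{g_j}\phi_*\,dv_{g_j}\to 0 .$$
Hence $u_j\to 0$ in measure. Being bounded in $L^p$, the sequence tends to $0$ in $L^1$. Theorem \ref{th:bound} now shows that it is bounded in $L^\infty$, and elliptic estimates give $\|u_j\|_\infty\leq C\|u_j\|_1\to 0$.

Write $u_j=a_j\phi_j+w_j$, with $\phi_j:=\phi_{g_j}$ and $w_j\perp\phi_j$. The second eigenvalue of $P_{g_j}$ stays away from $0$, so $\|w_j\|_\infty\leq C\|u_j\|_\infty^p$. It follows that $a_j>0$, that $u_j/a_j\to\phi_*$ uniformly, and that $\|w_j\|_\infty\leq Ca_j^p$. Testing the equation with $\phi_j$, we get
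$$\lambda_ja_j=\int_Mu_j^p\phi_j\,dv_{g_j}=a_j^p\Big(\int_M\phi_*^{p+1}dv_{g_*}+o(1)\Big),$$
so that $a_j^{p-1}\leq C\lambda_j$. At a minimum point of $\phi_j$ we have $0\leq u_j\leq a_jm_j+Ca_j^p$. Therefore $0<|m_j|\leq C\lambda_j<Cm_j^2$, which is impossible since $m_j\to 0$.\hfill$\Box$

\section{Lowering the GJMS operator}\label{sec:lower}

It remains to find a degenerate metric for which the set \eqref{U} is not empty. For this we need to move the spectrum of $P_g$ in a controlled way. Let
$$\B_g(u,v):=\int_Mv\,P_gu\,dv_g .$$
We fix $q>n$ and a background metric. For a bilinear form $\B$, we let $\|\B\|$ be the sum of its norms on $W^{k,2}\times W^{k,2}$ and on $W^{k,q}\times W^{k,q'}$, where $1/q+1/q'=1$. We also fix a real-analytic structure on $M$.

\begin{proposition}\label{prop:lower}
Let $k\geq 2$ and $n>2k$. Let $(g_\xi)$ and $(V_\xi)$ be continuous families of metrics and of smooth positive functions, indexed by a compact rectangle in $\R^2$. For every $\delta>0$ there is a continuous family $(\tilde g_\xi)$ of real-analytic metrics with nowhere vanishing Weyl tensor such that, for all $\xi$,
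$$\|\tilde g_\xi-g_\xi\|_{C^{k-1}}<\delta\qquad\hbox{and}\qquad \|\B_{\tilde g_\xi}-\mathcal L_\xi\|<\delta ,$$
where $\mathcal L_\xi(u,v):=\int_Mv\,(P_{g_\xi}-V_\xi)u\,dv_{g_\xi}$.
\end{proposition}

This is in the spirit of Lohkamp's theorem \cite{lohkamp} on decreasing the scalar curvature. The sign comes from the second variation of the total $Q$-curvature; compare M\o ller-\O rsted \cite{mo} for $n=2k$ and Lin-Yuan \cite{ly} for $k=2$. The computation we need is Lemma \ref{lem:second}.

\medskip\noindent{\it Proof of Proposition \ref{prop:lower}:} All choices below depend continuously on $\xi$, and all estimates are uniform in $\xi$. We omit this index.

\medskip\noindent{\bf Step 1: A local perturbation.} Take a chart $(x_1,\dots,x_n)$ and a smooth function $\zeta$ with compact support in it. Let $e_1,e_2,e_3$ be obtained from $dx_1,dx_2,dx_3$ by $g$-orthonormalization, and let $c_*>0$ be the constant of Lemma \ref{lem:second}. We let $H$ be the product of $\zeta\,(e_2\otimes e_2-e_3\otimes e_3)$ and of the smooth positive function for which
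$$c_*\,|dx_1|_g^{2k}\,|H|_g^2\sqrt{\det g}=\zeta^2 .$$
Then $\tr_gH=0$ and $H(\nabla x_1,\cdot)=0$. We set
$$g_\epsilon:=g+h,\qquad h:=\epsilon^k\cos(x_1/\epsilon)\,H .$$
Clearly $g_\epsilon\to g$ in $C^{k-1}$. We claim that
\begin{equation}\label{local}
\B_{g_\epsilon}(u,v)=\B_g(u,v)-\int\zeta^2uv\,dx+\mathcal E_\epsilon(u,v),\qquad\|\mathcal E_\epsilon\|=O(\epsilon).
\end{equation}

\medskip\noindent{\bf Step 2: Proof of \eqref{local}.} By naturality and scaling, $\sqrt{\det g}\,P_g$ is in coordinates a finite sum of terms $a(g)\,\partial^{\gamma_1}g\cdots\partial^{\gamma_l}g\,\partial^\alpha$. Here $a$ is a smooth function of the matrix $g$, and $|\gamma_1|+\dots+|\gamma_l|+|\alpha|=2k$. By self-adjointness,
$$\B_g(u,v)=\int_M(P_g1)\,uv\,dv_g+\frac12\int_M\big[vP_gu+uP_gv-P_g(uv)-uv\,P_g1\big]dv_g .$$
By the Leibniz rule, both $u$ and $v$ are differentiated in every term of the bracket. Hence $\B_{g_\epsilon}-\B_g$ is a finite sum of terms
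$$\int\big[b(g_\epsilon)-b(g)\big]\,\partial^\alpha u\,\partial^\beta v\,dx ,$$
where $b$ is a monomial as above containing $2k-|\alpha|-|\beta|$ derivatives. The terms with $\alpha=\beta=0$ come from $\sqrt{\det g}\,P_g1$. In all the others $|\alpha|,|\beta|\geq 1$, and after integrating by parts we may assume that $|\alpha|,|\beta|\leq k$.

We expand $b(g+h)$ in powers of $h$. The terms of degree at least three, including the Taylor remainder, have coefficients $O(\epsilon^k)$. The terms of degree $i\in\{1,2\}$ have the form
$$\epsilon^{ik-l}\int\tau(x_1/\epsilon)\,b_0(x)\,\partial^\alpha u\,\partial^\beta v\,dx,\qquad l+|\alpha|+|\beta|\leq 2k .$$
Here $l$ counts the derivatives falling on the cosines, $b_0$ is smooth with compact support, and $\tau$ is a trigonometric polynomial, of mean zero when $i=1$.

Suppose that $l<2k$. If $i=2$, or if $l<k$, the coefficient is $O(\epsilon)$. If $i=1$ and $l\geq k$, we integrate by parts $l-k+1$ times in $x_1$, each time taking a periodic primitive of $\tau$. The coefficients become $O(\epsilon)$, and $u$ carries at most $|\alpha|+l-k+1$ derivatives. This number is at most $k$, since either $|\beta|\geq 1$, or $\alpha=\beta=0$ and $l<2k$. The same holds for $v$. So all terms with $l<2k$ have norm $O(\epsilon)$.

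If $l=2k$, then $\alpha=\beta=0$ and no derivative falls on $g$ or on $H$. These terms therefore add up to
$$\int\big[\epsilon^{-k}q_1(x,x_1/\epsilon)+q_2(x,x_1/\epsilon)\big]\,uv\,dx ,$$
where $q_1(x,\cdot)$ and $q_2(x,\cdot)$ are the functions of Lemma \ref{lem:second} for the frozen tensors $g(x)$ and $H(x)$. By that lemma, $q_1=0$, and $q_2(x,\cdot)$ has mean $-\zeta(x)^2$. One integration by parts shows that the oscillating part of $q_2$ contributes $O(\epsilon)$. This proves \eqref{local}.

\medskip\noindent{\bf Step 3: Globalization.} Using a partition of unity by squares, we write $V\,dv_g$ as a finite sum of densities $\zeta_i^2\,dx$, each supported in a chart. We apply Step 1 for $i=1,2,\dots$, each time to the family produced by the previous step, with a sufficiently small $\epsilon$. This gives a family satisfying the two required inequalities. They persist under perturbations that are small in $C^\infty$, and we make two such perturbations.

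First we make the family smooth in $\xi$ and apply Thom's jet transversality theorem \cite{hirsch}. The condition $W=0$ defines a submanifold of the $2$-jets of metrics, of codimension $n(n+1)(n+2)(n-3)/12>n+2$. So, for a generic family, $W$ vanishes at no point $(\xi,x)$. Second, we project the metrics onto the span of a large finite number of eigentensors of the connection Laplacian of a real-analytic background metric. This makes them real-analytic and keeps $W\neq 0$. Proposition \ref{prop:lower} is proved.\hfill$\Box$

\section{The topological argument}\label{sec:top}

\noindent{\it Proof of Theorem \ref{th:path}:} We build a two-parameter family in which one parameter controls the sign of the first eigenvalue, and the other the sign of the minimum of the first eigenfunction.

\medskip\noindent{\bf Step 1: A shift.} Let $t$ be a continuous function on $[0,1]$ with $0<t(s)<\lambda(g_s)$. Let $G_s$ be the Green's kernel of the coercive operator $L_s:=P_{g_s}-t(s)$. If $\phi>0$ is the normalized first eigenfunction of $P_{g_0}$, then
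$$G_0(x,y)=\frac{\phi(x)\phi(y)}{\lambda(g_0)-t(0)}+G^\perp(x,y).$$
By \eqref{green}, $G^\perp$ is bounded below uniformly in $t(0)$. We choose $t(0)$ so close to $\lambda(g_0)$ that $G_0>0$. We choose $t(1)$ so small that $G_1(x_1,y_1)<0$ for some points $x_1\neq y_1$. By \eqref{green} again, there is a small ball $D$ centred at $y_1$ such that
$$G_s>0\ \hbox{ on }D\times D\ \hbox{ for all }s,\qquad G_1(x_1,\cdot)<0\ \hbox{ on }D .$$

\medskip\noindent{\bf Step 2: A potential supported in $D$.} Fix $\zeta\in C_c^\infty(D)$ with $\zeta\geq 0$ and $\zeta\not\equiv 0$, and define
$$\theta(s):=\min_f\ \frac{\int_MfL_sf\,dv_{g_s}}{\int_M\zeta^2f^2\,dv_{g_s}} .$$
This is a positive continuous function of $s$, and $1/\theta(s)$ is the largest eigenvalue of the compact self-adjoint operator $\zeta G_s\zeta$ on $L^2(\{\zeta>0\})$. The integral kernel of this operator is positive. By the Perron-Frobenius theorem, its largest eigenvalue is simple and has a positive eigenfunction $f_s$. Consequently $L_s-\theta(s)\zeta^2$ is nonnegative, and its null space is spanned by $\phi_s:=G_s(\zeta f_s)$. By Step 1,
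$$\phi_s>0\ \hbox{ on }D,\qquad \phi_0>0\ \hbox{ on }M,\qquad \phi_1(x_1)<0 .$$
For $\xi=(s,\tau)\in[0,1]\times[-\tau_0,\tau_0]$, we set
$$V_\xi:=t(s)+(\theta(s)+\tau)\zeta^2 .$$
We fix $\tau_0>0$ small. Then $V_\xi>0$, and the first eigenvalue $\lambda_\xi$ of $P_{g_s}-V_\xi$ is simple. We normalize the first eigenfunction $\phi_\xi$ by $\|\phi_\xi\|_2=1$ and $\int\zeta^2\phi_\xi\,dv_{g_s}>0$. With $m_\xi:=\min\phi_\xi$, we have
\begin{equation}\label{signs}
\lambda_{(s,-\tau_0)}>0>\lambda_{(s,\tau_0)}\quad\hbox{for all }s,\qquad m_{(0,\tau)}>0>m_{(1,\tau)}\quad\hbox{for all }\tau .
\end{equation}

\medskip\noindent{\bf Step 3: Back to GJMS operators.} We apply Proposition \ref{prop:lower} to $g_\xi:=g_s$ and $V_\xi$. As $\delta\to 0$, the volume forms converge uniformly and the quadratic forms converge in norm on $W^{k,2}$. By the min-max principle, the first two eigenvalues of $P_{\tilde g_\xi}$ converge to those of $P_{g_s}-V_\xi$. So the first one is simple for small $\delta$, and the normalized first eigenfunctions $\tilde\phi_\xi$ converge to $\phi_\xi$ in $L^2$, uniformly in $\xi$. The $L^q$ estimate for the fixed compact family of elliptic operators $P_{g_s}-V_\xi$ gives
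$$\|\tilde\phi_\xi\|_{W^{k,q}}\leq C\big(\|(P_{g_s}-V_\xi)\tilde\phi_\xi\|_{W^{-k,q}}+\|\tilde\phi_\xi\|_q\big)\leq C\delta\|\tilde\phi_\xi\|_{W^{k,q}}+C\|\tilde\phi_\xi\|_q .$$
By absorption and interpolation, $\tilde\phi_\xi$ is bounded in $W^{k,q}$. Since $q>n$, it converges uniformly to $\phi_\xi$. We fix $\delta$ so small that the continuous functions $\tilde\lambda_\xi:=\lambda(\tilde g_\xi)$ and $\tilde m_\xi:=\min\tilde\phi_\xi$ satisfy \eqref{signs}, and that the metrics $\tilde g_\xi$ lie in the interior of the given $C^{k-1}$-neighbourhood of the path.

\medskip\noindent{\bf Step 4: Conclusion.} By \eqref{signs} and the Poincar\'e-Miranda theorem, for every small $\epsilon>0$ there is a parameter $\xi_\epsilon$ at which
$$\tilde m_{\xi_\epsilon}=-\epsilon,\qquad\tilde\lambda_{\xi_\epsilon}=\epsilon^3 .$$
Along a sequence $\epsilon\to 0$ we have $\xi_\epsilon\to\xi_*$. The metric $g_*:=\tilde g_{\xi_*}$ has a simple first eigenvalue equal to $0$, with a nonnegative eigenfunction. This eigenfunction is real-analytic, hence positive almost everywhere. So $g_*$ is degenerate. The open set $\mathcal U$ of Proposition \ref{prop:deg} contains $\tilde g_{\xi_\epsilon}$ for small $\epsilon$ in our sequence, and thus it is not empty. Shrinking $\mathcal O$, we may assume that $\mathcal U$ lies in the given neighbourhood of the path. Its elements satisfy (ii) and are coercive, and Lemma \ref{lem:Qpos} gives the rest of (i). Theorem \ref{th:path} is proved.\hfill$\Box$

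\section{Product manifolds}\label{sec:prod}

\noindent{\it Proof of Theorem \ref{th:main}:} We take $M=N_1\times N_2$, where $N_2$ is a product of surfaces of genus two with the same constant curvature $-\kappa$. Let $\Delta_1$ and $\Delta_2$ be the Laplacians of $N_1$ and $N_2$. In Steps 2 and 3 we choose $N_1$ so that $P_g=F(\Delta_1,\Delta_2)$, for a polynomial $F$ which does not depend on the conformal structures of the surfaces. With $f:=F(0,\cdot)$, we shall also have:
\begin{itemize}
\item[(a)] $f(0)>0$, and $F(\alpha,\beta)>f(0)$ if $\alpha$ is a nonzero eigenvalue of $\Delta_1$ and $\beta\geq 0$;
\item[(b)] $f(\beta)>f(0)$ for $\beta\geq 3.8\,\kappa$;
\item[(c)] there is $\beta_*>0$ such that $0<f(\beta_*)<f(0)$ and $f$ increases on $[\beta_*,\infty)$.
\end{itemize}

\medskip\noindent{\bf Step 1: The path.} We assume (a), (b) and (c) for the moment. The Bolza surface, with curvature $-1$, has first nonzero eigenvalue larger than $3.8$ (Jenni \cite{jenni}, Strohmaier-Uski \cite{su}). Let $g_0$ be the metric for which all the surfaces are rescaled Bolza surfaces. By (a) and (b), the first eigenvalue of $P_{g_0}$ is simple and its eigenfunctions are the constants.

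We now deform one of the surfaces through metrics of curvature $-\kappa$, pinching a separating geodesic. Its first nonzero eigenvalue tends to $0$, see Buser \cite{buser}. We stop the first time this eigenvalue equals $\beta_*$, and call the resulting path $(g_s)_{s\in[0,1]}$. By (a) and (c), all the operators $P_{g_s}$ are coercive. Let $G$ be the Green's kernel of $P_{g_1}$, and let $\psi$ be an eigenfunction with eigenvalue $f(\beta_*)$. If $G$ were nonnegative, we would have
$$\frac{\|\psi\|_\infty}{f(\beta_*)}=\|G\psi\|_\infty\leq\|\psi\|_\infty\,\|G1\|_\infty=\frac{\|\psi\|_\infty}{f(0)},$$
contrary to (c). So Theorem \ref{th:path} applies to this path.

\medskip\noindent{\bf Step 2: The case $k=2$.} Let $N_2$ be a single surface, with $\kappa=1$. Let $N_1$ be a flat torus of dimension $n-2$ whose nonzero eigenvalues are at least $1$. With $J=R/(2(n-1))$ and $S=(\Ric-Jg)/(n-2)$, the Paneitz operator is
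$$P_g=\Delta_g^2-\hbox{div}_g\big(((n-2)Jg-4S)\nabla\,\cdot\,\big)+\frac{n-4}{2}\Big(\Delta_gJ+\frac n2J^2-2|S|^2\Big).$$
Here $J=-\frac1{n-1}$, and $S$ has the eigenvalue $\frac1{(n-1)(n-2)}$ on $N_1$ and $-\frac1{n-1}$ on $N_2$. Therefore
$$F(\alpha,\beta)=(\alpha+\beta)^2-\frac{n-2+\frac4{n-2}}{n-1}\,\alpha-\frac{n-6}{n-1}\,\beta+\frac{n-4}{2(n-1)^2}\Big(\frac n2-4-\frac2{n-2}\Big).$$
For $n\geq 12$, the constant term is positive and the coefficients of $\alpha$ and $\beta$ lie in $(-1,0)$. This gives (a) and (b). Property (c) holds with $\beta_*$ slightly smaller than $\frac{n-6}{n-1}$.

\medskip\noindent{\bf Step 3: The case $k\geq 3$.} By assumption, $\nu\geq 4$ and $\nu$ is not an odd integer. So there is an even integer $d$ such that
$$a:=d-1-\nu\in\{5/2,\ 3,\ 7/2\}.$$
We set $\kappa:=d-1=\nu+a$ and $m:=n-d=\nu+2k-a-1$. Then $\kappa\geq 7$ and $m\geq 6$. We let $N_2$ be a product of $d/2$ surfaces of curvature $-\kappa$, so that $\Ric=-(d-1)g$ on $N_2$.

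\medskip\noindent{\bf Step 3.1: The factor $N_1$.} We claim that there is a compact manifold $N_1$ of dimension $m$ with $\Ric=(m-1)g$ whose nonzero eigenvalues are at least $4(m+3)$.

Suppose first that $m=2r-1$ with $r\geq 2$. We use a classical space form, see Wolf \cite{wolf}. Take a prime $\pi_0\equiv 1\pmod{4r}$ and an integer $t$ of multiplicative order $r$ modulo $\pi_0$. Let $\varsigma$ and $\varpi$ be primitive roots of unity of orders $\pi_0$ and $4r$. Consider the unitary maps of $\mathbb C^r$
$$X=\hbox{diag}\big(\varsigma,\varsigma^t,\dots,\varsigma^{t^{r-1}}\big),\qquad Y(z_1,\dots,z_r)=(z_2,\dots,z_r,\varpi z_1).$$
Then $YXY^{-1}=X^t$ and $Y^r=\varpi\,\hbox{Id}$, so they generate a group $\mathcal G$ of order $4r^2\pi_0$. By Sylow's theorem, an element of prime order is conjugate to a power of $X$ or of $Y$. In the second case it is a scalar. In neither case does it have the eigenvalue $1$, so $\mathcal G$ acts freely on $S^m$. The group is irreducible on $\mathbb C^r$ and contains $i\,\hbox{Id}$. Thus it fixes no nonzero polynomial of odd degree, and its only invariant quadratic forms are the multiples of $|z|^2$. There is therefore no invariant spherical harmonic of degree $1$, $2$ or $3$, and $N_1=S^m/\mathcal G$ has the required property.

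If $m$ is even, we take the product of two such space forms, of dimensions $3$ and $m-3$, rescaled so that $\Ric=(m-1)g$. This works because $(m+3)/(m-1)$ decreases with $m$. The claim is proved.

\medskip\noindent{\bf Step 3.2: The operator.} The Poincar\'e metric of $N_1\times N_2$ is given by
$$g_r=(1-r^2/4)^2\,g_{N_1}+(1+r^2/4)^2\,g_{N_2},$$
see Gover-Leitner \cite{gl}. By \eqref{D} and \eqref{PD}, $P_g=F(\Delta_1,\Delta_2)$ for a polynomial $F$ depending only on $k$, $m$ and $d$. It was factorized by Case-Malchiodi \cite{cm}. In our notation,
\begin{equation}\label{F}
F\big(l(l+m-1),\beta\big)=\prod_{i=0}^{k-1}\big[\beta+(l+2i-a)(l+2i+\nu)\big]\qquad\hbox{for all }l,\beta\in\R .
\end{equation}
For completeness, we check this on $S^m\times\mathbb H^d$. This is $(\R^{m+1}\setminus\{0\})\times\R^{d-1}$ with the metric $\varrho^{-2}dx^2$, where $\varrho$ is the norm of the first component. So $P_g=\varrho^{\nu+2k}\Delta^k\varrho^{-\nu}$. Let $Y_l$ be a spherical harmonic of degree $l$ on $S^m$, and let $z\in\R$. The function $\varrho^zY_l$ is a joint eigenfunction of $\Delta_1$ and $\Delta_2$, with eigenvalues $l(l+m-1)$ and $\beta=z(\kappa-z)$. Since $\Delta(\varrho^{e}Y_l)=(l-e)(l+e+m-1)\varrho^{e-2}Y_l$, the operator $P_g$ multiplies it by
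$$\prod_{i=0}^{k-1}(l+2i+\nu-z)(l-2i-\nu+m-1+z)=\prod_{i=0}^{k-1}(l+2i+\nu-z)(l+2i-a+z),$$
where we changed $i$ into $k-1-i$ in the second factor. This is the right-hand side of \eqref{F}. Both sides of \eqref{F} are polynomials, so the identity holds for all $l$ and $\beta$.

\medskip\noindent{\bf Step 3.3: Proof of (a), (b) and (c).} By \eqref{F}, $f(\beta)=\prod_i(\beta-b_i)$ with $b_i=(a-2i)(\nu+2i)$. We have $b_0>b_1>0$, and $b_i<0$ for $i\geq 2$. Hence $f(0)>0$, and (c) holds with $\beta_*$ slightly larger than $b_0$.

A nonzero eigenvalue of $\Delta_1$ has the form $l(l+m-1)$ with $l\geq 4$. For $l\geq 4$ and $\beta\geq 0$, the factors in \eqref{F} are positive and increase with $l$ and $\beta$. So the product is at least its value at $l=4$, $\beta=0$, which is
$$f(0)\cdot\frac{(2k-a)(2k+2-a)}{a(a-2)}\cdot\frac{(2k+\nu)(2k+2+\nu)}{\nu(\nu+2)} .$$
Both fractions exceed $1$, because $k\geq 3$ and $a\leq 7/2$. This proves (a).

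Finally, $b_0\leq a\kappa$ and $b_1\leq(a-2)\kappa$. Since $\kappa\geq 7$, also $|b_2|\leq(4-a)(11-a)\kappa/7$. For $\beta\geq 3.8\,\kappa$ we obtain
$$\frac{f(\beta)}{f(0)}\geq\Big(\frac{3.8}{a}-1\Big)\Big(\frac{3.8}{a-2}-1\Big)\Big(\frac{26.6}{(4-a)(11-a)}+1\Big).$$
For $a=5/2$, $3$ and $7/2$, the right-hand side exceeds $10$, $3.2$ and $1.06$ respectively. This proves (b).

\medskip\noindent{\bf Step 4: The scalar curvature.} For $k\geq 3$, the metrics $g_s$ have scalar curvature
$$m(m-1)-d(d-1)=2(k-1-a)(n-1).$$
This is positive when $k\geq 5$. Theorem \ref{th:path} provides $\mathcal U$ in any $C^{k-1}$-neighbourhood of the path, so we can keep the scalar curvature positive on $\mathcal U$. The proof of Theorem \ref{th:main} is complete.\hfill$\Box$

\section{Some remarks}\label{sec:rem}

\noindent The failure of existence is not caused by a failure of minimization. On $\mathcal U$ the eigenvalue $\lambda(g)$ is as small as we wish, so the infimum of $\int uP_gu\,dv_g/\|u\|_{p+1}^2$ lies below the Euclidean threshold. By \cite[Theorem 3]{maz}, it is attained by a $C^{2k}$ solution of $P_gu=|u|^{p-1}u$. By (ii), this minimizer changes sign, and so does every other nontrivial solution.

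\medskip\noindent For $k=2$, our examples cannot have positive Yamabe invariant, in view of \cite{ghl} and \cite{gm}.

\medskip\noindent The condition $n-2k\not\equiv 2\pmod 4$ is used only to make $d$ even in Section \ref{sec:prod}. In the remaining dimensions, the same proof would work with $a=3$ and with one factor of $N_2$ equal to a compact hyperbolic $3$-manifold whose first nonzero eigenvalue is at least $7.6$. Numerical computations \cite{cs} indicate that such manifolds exist, but we do not rely on them.

\medskip\noindent The condition $n\geq 2k+8$ has a different origin. It says that the Weyl term $\mu^4$ is at least as large as the interaction $\mu^\nu$ between a bubble and a bounded background. We do not know whether coercivity implies existence when $2k<n<2k+8$.

\section{Appendix: Green's kernels}

Let $\Gamma(x)=b_{n,k}|x|^{-2\nu}$, with $b_{n,k}>0$, be the fundamental solution of $\Delta^k$ in $\rn$. We identify an operator with its integral kernel.

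\begin{lemma}\label{lem:param}
Let $L=P_g-t$, where $(g,t)$ ranges over a compact set of metrics and real numbers. There are a kernel $K$, smooth off the diagonal, and a smooth kernel $\mathcal R$ such that
$$f=K(Lf)+\mathcal Rf\quad\hbox{for all }f\in C^{2k}(M),\qquad 0\leq K(x,y)\leq C\,d(x,y)^{-2\nu},$$
and $d(x,y)^{2\nu}K(x,y)\to b_{n,k}$ as $d(x,y)\to 0$. These estimates, and the bounds on $\mathcal R$ and its derivatives, are uniform.
\end{lemma}

\noindent{\it Proof of Lemma \ref{lem:param}:} The elliptic operator $L$ has a classical pseudodifferential parametrix with principal symbol $|\xi|_g^{-2k}$, see \cite[Section 18.1]{hormander}, and the construction is uniform on compact families. Since $2k<n$, the kernel of the parametrix is $b_{n,k}\,d(x,y)^{-2\nu}(1+o(1))$ near the diagonal. We multiply it by a cut-off function supported where it is positive. This changes only the smooth remainder.\hfill$\Box$

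\medskip\noindent If $L$ is invertible, its Green's kernel satisfies $G=K+\mathcal RG$. If $\Pi$ is the projection onto a simple first eigenfunction, the inverse of $L$ on the orthogonal complement satisfies $G^\perp=K-K\Pi+\mathcal RG^\perp$. Therefore
\begin{equation}\label{green}
|G-K|\leq C,\qquad|G^\perp-K|\leq C,
\end{equation}
where each bound is uniform as long as the corresponding inverse is bounded on $L^2$. The same statements hold for $(1+\Delta_g)^k$.

\begin{lemma}\label{lem:Qpos}
If $P_g$ is coercive, then $g$ is conformal to a metric of positive $Q$-curvature.
\end{lemma}

\noindent{\it Proof of Lemma \ref{lem:Qpos}:} We need a smooth $f>0$ such that $Gf>0$. Suppose that there is none. By the Hahn-Banach theorem in $C^0(M)$, there is a nonzero measure $\sigma\geq 0$ with $\int Gf\,d\sigma\leq 0$ for all smooth $f>0$. This means that $G\sigma\leq 0$. By \eqref{green}, the kernel of $(1+\Delta_g)^{-k}$ is at most $CG+C$, so that $(1+\Delta_g)^{-k}\sigma\leq C$. Pairing with the nonnegative functions $e^{-\tau\Delta_g}\sigma$ and letting $\tau\to 0$, we find that $\sigma\in W^{-k,2}(M)$. Then
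$$\langle G\sigma,\sigma\rangle=\lim_{\tau\to 0}\,\langle G\sigma,e^{-\tau\Delta_g}\sigma\rangle\leq 0 ,$$
which contradicts coercivity.\hfill$\Box$

\section{Appendix: The Poincar\'e metric and the second variation}

We recall the description of $P_g$ from Fefferman-Graham \cite{fg} and Graham-Zworski \cite{gz}. Since $2k<n$, there is a unique even polynomial $g_r=g+g_{(2)}r^2+\dots+g_{(2k)}r^{2k}$ such that $r^{-2}(dr^2+g_r)$ is Einstein to the corresponding order. Set $v:=\log\sqrt{\det g_r/\det g}$. Let primes denote $\partial_r$, and take traces and norms with respect to $g_r$. Modulo $O(r^{2k})$, the Einstein equations give
\begin{gather}
rg_r''+(1-n)g_r'-(\tr g_r')g_r-rg_r'g_r^{-1}g_r'+\tfrac r2(\tr g_r')g_r'-2r\Ric(g_r)=0,\label{ein1}\\
v''-r^{-1}v'=-\tfrac14|g_r'|^2 .\label{ein2}
\end{gather}
Consider the operator
\begin{equation}\label{D}
\mathcal D\Phi:=-\Phi''+\frac{2k-1}{r}\,\Phi'-v'\Big(\Phi'+\frac\nu r\,\Phi\Big)+\Delta_{g_r}\Phi .
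\end{equation}
For $f\in C^\infty$, there is a unique $\Phi=f+\Phi_2r^2+\dots+\Phi_{2k-2}r^{2k-2}$ with $\mathcal D\Phi=O(r^{2k-2})$. Writing $[\,\cdot\,]_l$ for the coefficient of $r^l$, one has
\begin{equation}\label{PD}
P_gf=(-1)^{k-1}\,4^{k-1}\,((k-1)!)^2\,[\mathcal D\Phi]_{2k-2}.
\end{equation}

\begin{lemma}\label{lem:second}
Let $k\geq 2$ and $n>2k$. Let $\gamma$ be a constant metric on $\rn$, and let $H$ be a constant symmetric tensor with $\tr_\gamma H=0$ and $H(\nabla y_1,\cdot)=0$. For $\gamma_t:=\gamma+t\cos(y_1)H$, write
$$\sqrt{\det\gamma_t}\ P_{\gamma_t}1=t\,q_1(y_1)+t^2q_2(y_1)+O(t^3).$$
Then $q_1=0$, and the mean value of $q_2$ is $-c_*\,|dy_1|_\gamma^{2k}\,|H|_\gamma^2\sqrt{\det\gamma}$, where $c_*>0$ depends only on $n$ and $k$.
\end{lemma}

\noindent{\it Proof of Lemma \ref{lem:second}:} By a linear change of variables and by scaling, we may assume that $\gamma$ is the Euclidean metric. At first order in $t$, the Ricci tensor of $\gamma_t$ is $\frac t2\cos(y_1)H$. So \eqref{ein1} is solved by
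$$g_r=\gamma+t\,\varphi(r)\cos(y_1)H+O(t^2),\qquad r\varphi''+(1-n)\varphi'-r\varphi=O(r^{2k}),\qquad\varphi(0)=1 .$$
Writing $\varphi=\sum_{i\leq k}\varphi_ir^{2i}$, we get $2i(2i-n)\varphi_i=\varphi_{i-1}$. Since $2k<n$, it follows that $(-1)^i\varphi_i>0$ for all $i\leq k$.

As $H$ is trace-free, $v=O(t^2)$. Let $\bar v(r)$ be the mean value in $y_1$ of the coefficient of $t^2$ in $v$. Averaging \eqref{ein2} and taking the coefficient of $r^{2k-2}$, we obtain
$$2k(2k-2)\,[\bar v]_{2k}=-\frac{|H|^2}{2}\sum_{i=1}^{k-1}i(k-i)\,\varphi_i\varphi_{k-i}.$$
The sum is not empty, and all its terms have the sign $(-1)^k$. Hence $(-1)^k[\bar v]_{2k}$ is a negative multiple of $|H|^2$.

Now take $f=1$. Since $v=O(t^2)$, we have $\Phi=1+t^2\Psi+O(t^3)$, where $\Psi$ is periodic in $y_1$ and has degree at most $2k-2$ in $r$. Thus $P_{\gamma_t}1=O(t^2)$, which means that $q_1=0$. Let $\bar\Psi$ be the mean value of $\Psi$. The mean value of the coefficient of $t^2$ in $\mathcal D\Phi$ is
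$$-\bar\Psi''+\frac{2k-1}{r}\,\bar\Psi'-\frac\nu r\,\bar v' .$$
Only the last term contributes to the coefficient of $r^{2k-2}$. By \eqref{PD}, the mean value of $q_2$ is therefore
$$(-1)^k\,4^{k-1}((k-1)!)^2\,2k\nu\,[\bar v]_{2k},$$
a negative multiple of $|H|^2$. Lemma \ref{lem:second} is proved.\hfill$\Box$

\begin{thebibliography}{99}

\bibitem{branson} T. Branson, \emph{Sharp inequalities, the functional determinant, and the complementary series}, Trans. Amer. Math. Soc. 347 (1995), 3671--3742.

\bibitem{buser} P. Buser, \emph{Geometry and spectra of compact Riemann surfaces}, Birkh\"auser, 1992.

\bibitem{cm} J. S. Case and A. Malchiodi, \emph{A factorization of the GJMS operators of special Einstein products and applications}, J. Lond. Math. Soc. (2024).

\bibitem{cs} N. J. Cornish and D. N. Spergel, \emph{On the eigenmodes of compact hyperbolic 3-manifolds}, preprint (1999).

\bibitem{fg} C. Fefferman and C. R. Graham, \emph{The ambient metric}, Ann. of Math. Studies 178, Princeton University Press, 2012.

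\bibitem{glw} L. Gong, M. Li and J. Wei, \emph{A counterexample to a strong maximum principle for the sixth-order GJMS operator}, arXiv:2608.24148.

\bibitem{gl} A. R. Gover and F. Leitner, \emph{A sub-product construction of Poincar\'e-Einstein metrics}, Internat. J. Math. 20 (2009), 1263--1287.

\bibitem{gjms} C. R. Graham, R. Jenne, L. J. Mason and G. A. J. Sparling, \emph{Conformally invariant powers of the Laplacian. I. Existence}, J. London Math. Soc. 46 (1992), 557--565.

\bibitem{gz} C. R. Graham and M. Zworski, \emph{Scattering matrix in conformal geometry}, Invent. Math. 152 (2003), 89--118.

\bibitem{ghl} M. J. Gursky, F. Hang and Y.-J. Lin, \emph{Riemannian manifolds with positive Yamabe invariant and Paneitz operator}, Int. Math. Res. Not. (2016), 1348--1367.

\bibitem{gm} M. J. Gursky and A. Malchiodi, \emph{A strong maximum principle for the Paneitz operator and a non-local flow for the $Q$-curvature}, J. Eur. Math. Soc. 17 (2015), 2137--2173.

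\bibitem{hy} F. Hang and P. C. Yang, \emph{$Q$-curvature on a class of manifolds with dimension at least 5}, Comm. Pure Appl. Math. 69 (2016), 1452--1491.

\bibitem{hirsch} M. W. Hirsch, \emph{Differential topology}, Springer, 1976.

\bibitem{hormander} L. H\"ormander, \emph{The analysis of linear partial differential operators III}, Springer, 1985.

\bibitem{jenni} F. Jenni, \emph{\"Uber den ersten Eigenwert des Laplace-Operators auf ausgew\"ahlten Beispielen kompakter Riemannscher Fl\"achen}, Comment. Math. Helv. 59 (1984), 193--203.

\bibitem{lp} J. M. Lee and T. H. Parker, \emph{The Yamabe problem}, Bull. Amer. Math. Soc. 17 (1987), 37--91.

\bibitem{li} M. Li, \emph{On the positivity of Yamabe invariant and Paneitz operator}, arXiv:2608.09279.

\bibitem{lx} Y. Y. Li and J. Xiong, \emph{Compactness of conformal metrics with constant $Q$-curvature. I}, Adv. Math. 345 (2019), 116--160.

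\bibitem{lz} Y. Y. Li and L. Zhang, \emph{Compactness of solutions to the Yamabe problem. II}, Calc. Var. Partial Differential Equations 24 (2005), 185--237.

\bibitem{ly} Y.-J. Lin and W. Yuan, \emph{Deformations of $Q$-curvature I}, arXiv:1512.05389.

\bibitem{lohkamp} J. Lohkamp, \emph{Scalar curvature and hammocks}, Math. Ann. 313 (1999), 385--407.

\bibitem{marques} F. C. Marques, \emph{A priori estimates for the Yamabe problem in the non-locally conformally flat case}, J. Differential Geom. 71 (2005), 315--346.

\bibitem{maz} S. Mazumdar, \emph{GJMS-type operators on a compact Riemannian manifold: Best constants and Coron-type solutions}, J. Differential Equations 261 (2016), 4997--5034.

\bibitem{mn} S. Mazumdar and C. B. Ndiaye, \emph{Barycenter technique for the higher order $Q$-curvature equation}, arXiv:2603.06249.

\bibitem{mp} S. Mazumdar and B. Premoselli, \emph{Compactness of conformal metrics with constant $Q$-curvature of higher order}, preprint (2025).

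\bibitem{mv} S. Mazumdar and J. V\'etois, \emph{Existence results for the higher-order $Q$-curvature equation}, Calc. Var. Partial Differential Equations 63 (2024); arXiv:2007.10180.

\bibitem{mo} N. M. M\o ller and B. \O rsted, \emph{Rigidity of conformal functionals on spheres}, arXiv:0902.4067.

\bibitem{su} A. Strohmaier and V. Uski, \emph{An algorithm for the computation of eigenvalues, spectral zeta functions and zeta-determinants on hyperbolic surfaces}, Comm. Math. Phys. 317 (2013), 827--869.

\bibitem{wx} J. Wei and X. Xu, \emph{Classification of solutions of higher order conformally invariant equations}, Math. Ann. 313 (1999), 207--228.

\bibitem{wolf} J. A. Wolf, \emph{Spaces of constant curvature}, sixth edition, AMS Chelsea, 2011.

\end{thebibliography}

\end{document}
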